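# Viscosity in one direction does not stabilize the planar Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the zero solution of the two-dimensional Navier–Stokes equations with only horizontal viscosity is unstable in $H^2(\mathbb R^2)$. There are data with smooth, compactly supported vorticity, arbitrarily small in any Sobolev space, for which the $H^2$ norm tends to infinity at least like a power of $t$. Such growth occurs for every mirror-symmetric pair of touching vortices above an explicit Reynolds number, and unbounded growth is Baire generic. For the dissipation $|\partial_x|^{2\alpha}$ with $3/4<\alpha\le1$ we prove instability in every $H^s$, $s>1$, so the known stability range $\alpha\le3/4$ is sharp. Finally, for MHD with equal horizontal viscosity and resistivity $\nu$, we show that the optimal $H^2$ stability threshold near a strong vertical field $\gamma e_2$ is $\sqrt{\nu\gamma}$.

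## 1. Introduction

Let $\Lambda=|\partial_x|$ and consider
$$\partial_tu+u\cdot\nabla u+\nabla p+\Lambda^{2\alpha}u=0,\qquad \nabla\cdot u=0,\qquad (x,y)\in\mathbb R^2. \tag{1}$$
The main case is $\alpha=1$, ordinary horizontal viscosity. The viscosity coefficient has been normalized to one by scaling. We write $\|\cdot\|$ for the $L^2$ norm and $\omega=\partial_xu_2-\partial_yu_1$ for the vorticity. Smooth solutions are global and satisfy
$$\frac d{dt}\|u\|^2=-2\|\Lambda^\alpha u\|^2,\qquad \frac d{dt}\|\omega\|^2=-2\|\Lambda^\alpha\omega\|^2. \tag{2}$$
Thus the zero solution is stable in $H^1$. Whether it is stable in $H^2(\mathbb R^2)$ when $\alpha=1$ is a well-known open problem; see [DWXZ, WWZ, WYZZ].

### Previous results

The best previous results all prove stability in modified settings.

- Dong, Wu, Xu and Zhu [DWXZ] proved $H^2$ stability for $\alpha=1$ on $\mathbb T\times\mathbb R$.
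- Wang, Wu and Zhu [WWZ] proved stability in $H^k(\mathbb R^2)$, for integers $k\ge3$, when $0\le\alpha\le3/4$. For $3/4<\alpha<1$, they and Shen, Wu and Zhu [SWZ] obtained stability under additional low-frequency hypotheses.
- Paicu and Zhu [PZ] proved stability on $\mathbb R^2$ for $\alpha=1$ when the vorticity is also odd in the dissipative variable and small in a weighted space.
- Wu, Yan, Zhu and Zhu [WYZZ] proved $H^2$ stability on $\mathbb R^2$ after coupling the fluid to a background magnetic field $\gamma e_2$. For equal viscosity and resistivity $\nu\le\gamma$, their threshold is $\nu^{2/3}\gamma^{1/3}$.

We answer the original question in the negative.

### New results

A *dipole* is a vorticity $\omega_0\in C_c^\infty(\mathbb R^2)$ that is odd in $y$, is nonnegative for $y>0$, and whose support meets the axis $\{y=0\}$. Its velocity belongs to $H^\infty=\bigcap_mH^m$. Its circulation
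$$\Gamma=\int_{y>0}\omega_0>0$$
is the Reynolds number. Put
$$G(\xi)=\frac{e^{-\xi^2/4}}{\sqrt{4\pi}},\qquad \bar G(\xi)=\int_\xi^\infty G,\qquad F(\xi)=\frac{2G(\xi)}{(e^{\Gamma/2}-1)^{-1}+\bar G(\xi)},\qquad \kappa(\Gamma)=\frac14\int_{\mathbb R}F^2G\,d\xi .$$
The function $\kappa$ increases continuously and strictly from $0$ to a limit $\kappa_\infty$. Lemma 10 shows that $\kappa_\infty>1/2$, so there is a unique $\Gamma_*$ with $\kappa(\Gamma_*)=1/2$. Numerically, $\kappa_\infty\approx0.596$ and $\Gamma_*\approx10.6$; the proofs do not use these values.

**Theorem 1.** *Let $\alpha=1$, let $\omega_0$ be a dipole, and let $\kappa=\kappa(\Gamma)$. Then $\|u(t)\|\le C(1+t)^{-1/4}$, and the following hold.*

*(a) If $\Gamma>\Gamma_*$, so that $2\kappa-1>0$, then*
$$\lim_{t\to\infty}t^{-\beta}\|\nabla\omega(t)\|=\infty\qquad\text{for every }\beta<\frac{2\kappa-1}{4}.$$

*(b) For every $\Gamma>0$, we have $\sup_t\|u(t)\|_{H^s}=\infty$ whenever $s>\max\{2,1/\kappa\}$.*

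No $H^m$ norm controls $\Gamma$, so this gives instability in a strong form.

**Corollary 2.** *Let $\alpha=1$. There is $\beta>0$ such that, for all $m\ge0$ and $\varepsilon>0$, some solution with $\omega_0\in C_c^\infty$ satisfies*
$$\|u_0\|_{H^m}\le\varepsilon,\qquad \|u(t)\|_{H^2}\ge t^\beta\quad\text{for all large }t.$$

The next theorem shows that both the exponent $3/4$ in [WWZ] and the regularity $H^1$ in (2) are sharp.

**Theorem 3.** *Let $3/4<\alpha\le1$ and $s>1$. For all $\varepsilon,M>0$ there are a divergence-free $u_0\in C_c^\infty$ and a time $T\ge M$ with*
$$\|u_0\|_{H^s}\le\varepsilon,\qquad \|u(T)\|_{H^s}\ge M .$$

Growth is also typical, with no symmetry assumption. Let $H^s_{\rm div}$ denote the divergence-free fields in $H^s$. A residual set is one containing a dense $G_\delta$.

**Theorem 4.** *Let $3/4<\alpha\le1$ and $s>1$. For $u_0$ in a residual subset of $H^s_{\rm div}$, we have $\limsup_{t\to\infty}\|u(t)\|_{H^s}=\infty$. If $\alpha=1$ and $s\ge2$, then on a residual subset*
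$$\limsup_{t\to\infty}t^{-\beta}\|u(t)\|_{H^2}=\infty\qquad\text{for every }\beta<\frac{2\kappa_\infty-1}4 .$$

So the magnetic field in [WYZZ] removes a true instability. Our last result determines how strong it must be. For velocity $u$, magnetic field $\gamma e_2+b$, and equal horizontal viscosity and resistivity $\nu$, the Elsässer variables $z^\pm=u\pm b$ satisfy
$$\partial_tz^\pm\mp\gamma\partial_yz^\pm+z^\mp\cdot\nabla z^\pm+\nabla p=\nu\partial_x^2z^\pm,\qquad\nabla\cdot z^\pm=0. \tag{3}$$
Write $\|z\|_{H^2}^2=\sum_\pm\sum_{|j|\le2}\|\partial^jz^\pm\|^2$.

**Theorem 5.** *Let $\nu,\gamma>0$.*

*(a) There is an absolute constant $c>0$ such that, if $\|z_0\|_{H^2}\le c\min\{\gamma,\sqrt{\nu\gamma}\}$, the solution of (3) is global and $\sup_t\|z(t)\|_{H^2}\le2\|z_0\|_{H^2}$.*

*(b) For every $M$ there is $K$ such that, whenever $\gamma\ge K^4\nu$, some $z_0\in C_c^\infty$ with $\|z_0\|_{H^2}\le K\sqrt{\nu\gamma}$ has $\sup_t\|z(t)\|_{H^2}>M\|z_0\|_{H^2}$.*

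Thus, for $\nu\ll\gamma$, the scale $\sqrt{\nu\gamma}$ is optimal for a stability estimate whose constant is independent of $\nu$ and $\gamma$, as in [WYZZ]. We do not claim that $\Gamma_*$ or the growth exponents in Theorems 1 and 4 are optimal.

### The mechanism

On the axis of a mirror-symmetric flow, the horizontal velocity solves a Burgers equation forced by the pressure. For long, flat flows this force is negligible. A Burgers rarefaction stretches the fluid horizontally and therefore compresses it vertically, where there is no diffusion.

For a dipole, the velocity on the axis converges to the Burgers diffusion wave $t^{-1/2}F(x/\sqrt t)$ of Hopf [H]. We view vorticity as a density of particles that diffuse horizontally. The growth comes from rare particles whose horizontal motion looks like a Brownian motion without drift. They carry circulation of about $t^{-\kappa}$ into a box of size about $t^{1/2}\times t^{-\kappa}$ adjacent to the axis, on which $\omega=0$. This forces a large gradient.

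Several auxiliary ideas come from earlier work. Turning Lagrangian stretching into norm growth by a high-frequency perturbation goes back to Koch [K]; see also [LH]. A Baire argument of our type was used for the Euler equations in [EMS]. Theorem 5(a) uses an interaction potential in the spirit of Glimm [G], as do [DPZ, WYZZ]; we apply it to the whole $H^2$ energy density at once.

## 2. The equation on the axis

Throughout, $3/4<\alpha\le1$ and $\nabla^\perp=(-\partial_y,\partial_x)$. Divergence-free data in $H^\infty$ give a unique solution of (1) in $C^\infty([0,\infty);H^\infty)$. As for the Euler equations [MB], this follows from the maximum principle for $\omega$ and the Beale–Kato–Majda criterion. The pressure is $p=(-\Delta)^{-1}\partial_i\partial_j(u_iu_j)\in H^\infty$.

In the mixed norm $L^q_yL^r_x$, the $x$ norm is taken first. We use the standard inequalities
$$\|f\|_{L^2_yL^\infty_x}\le C\|f\|^{1-\frac1{2a}}\|\Lambda^af\|^{\frac1{2a}}\quad(\tfrac12<a\le1),\qquad \|f\|_{L^\infty_yL^2_x}\le C\|f\|_{H^1}, \tag{4}$$
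and, on the line,
$$\|\Lambda^a(fg)\|\le C\big(\|f\|_\infty\|\Lambda^ag\|+\|g\|_\infty\|\Lambda^af\|\big)\qquad(0\le a\le1). \tag{5}$$
If $v\in H^1$ is divergence free, then $\partial_y\int v_2^2\,dx=-2\int v_2\partial_xv_1\,dx$. Hence
$$\|v_2\|_{L^\infty_yL^2_x}\le C\|\Lambda^{1/2}v\|. \tag{6}$$

Call $u$ *mirror symmetric* if $u_1$ is even and $u_2$ is odd in $y$. The flow preserves this symmetry. For such solutions put
$$U(x,t)=u_1(x,0,t),\qquad P(x,t)=p(x,0,t).$$
Since $u_2$ vanishes on the axis,
$$U_t+UU_x+\Lambda^{2\alpha}U=-P_x. \tag{7}$$

**Lemma 6.** *For mirror-symmetric $u\in H^\infty$,*
$$\|P\|\le C\|u\|^{1/2}\|\partial_xu\|^{3/2},\qquad \|\Lambda^{1-\alpha}P\|\le C\|u\|_{H^1}\|\Lambda^\alpha u\|_{H^1}.$$

*Proof.* The function $q=p+u_2^2$ equals $P$ on the axis and solves
$$-\Delta q=\partial_x^2(u_1^2-u_2^2)+2\partial_x\partial_y(u_1u_2).$$
Take the Fourier transform in $x$. The Green function of $k^2-\partial_y^2$ is $e^{-|k||y|}/(2|k|)$, so
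$$|\widehat P(k)|\le C|k|\int_{\mathbb R}e^{-|k||y|}\,|\widehat{u\otimes u}(k,y)|\,dy .$$
Minkowski's inequality gives $\|P\|\le C\|\partial_x(u\otimes u)\|_{L^1_yL^2_x}$. The first estimate now follows from (4).

For the second, use Minkowski's inequality and $|k|^{2-\alpha}\le|k|^\alpha$ when $|k|\le1$. When $|k|\ge1$, use Cauchy–Schwarz in $y$ and $|k|^{3/2-\alpha}\le|k|^\alpha$. This gives
$$\|\Lambda^{1-\alpha}P\|\le C\|\Lambda^\alpha(u\otimes u)\|_{L^1_yL^2_x}+C\|\Lambda^\alpha(u\otimes u)\|.$$
By (5), the right side is at most $C\|u\|_{L^2_yL^\infty_x}\big(\|\Lambda^\alpha u\|+\|\Lambda^\alpha u\|_{L^\infty_yL^2_x}\big)$. Apply (4). ∎

## 3. Dipoles: proof of Theorem 1 and Corollary 2

In this section $\alpha=1$ and $\omega_0$ is a dipole. Constants may depend on $\omega_0$. The facts we use from stochastic calculus are standard; see [RY].

### 3.1. Decay of the energy

The vorticity equation $\partial_t\omega+\nabla\cdot(u\omega)=\partial_x^2\omega$ is the Fokker–Planck equation of the diffusion
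$$dZ_t=u(Z_t,t)\,dt+\sqrt2\,e_1\,dB_t, \tag{8}$$
where $B$ is a standard one-dimensional Brownian motion. On bounded time intervals, $u$ and all its derivatives are bounded. Since $u_2=0$ on the axis, particles never cross it. Therefore, if $Z_0$ has density $\Gamma^{-1}\omega_0\mathbf 1_{y>0}$, then $Z_t$ has density $\Gamma^{-1}\omega(t)\mathbf 1_{y>0}$.

In particular, $\omega(t)\ge0$ for $y>0$ and $\int_{y>0}\omega(t)=\Gamma$. The impulse $I=\int_{y>0}y\,\omega$ is also conserved, because integration by parts gives
$$I'=\int_{y>0}u_2\omega=\frac12\int_{\mathbb R^2}u_2(\partial_xu_2-\partial_yu_1)=0 .$$

**Lemma 7.** *We have $\|u(t)\|^2\le C(1+t)^{-1/2}$ and $\int_0^\infty\|P(t)\|\,dt<\infty$.*

*Proof.* The Dirichlet Green function of $k^2-\partial_y^2$ on the half-line satisfies
$$0\le g_k(y,y')=\frac{e^{-|k||y-y'|}-e^{-|k|(y+y')}}{2|k|}\le y .$$
Also $|\widehat\omega(k,y)|\le\int\omega(x,y)\,dx$ for $y>0$. Hence
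$$\int_0^\infty|\widehat u(k,y)|^2dy=\int_0^\infty\!\!\int_0^\infty g_k(y,y')\,\widehat\omega(k,y)\,\overline{\widehat\omega(k,y')}\,dy\,dy'\le\Gamma I .$$
We now follow Nash's argument. Splitting frequencies at $|k|=\rho$ gives
$$\|u\|^2\le C\rho+\rho^{-2}\|\partial_xu\|^2\qquad\text{for all }\rho>0.$$
Thus $\|u\|^6\le C\|\partial_xu\|^2$, and (2) yields the decay of $\|u\|^2$.

By Lemma 6, Hölder's inequality and (2),
$$\int_T^{2T}\|P\|\,dt\le CT^{1/4}\|u(T)\|^2\le CT^{-1/4}.$$
Sum over dyadic $T\ge1$. ∎

### 3.2. Convergence to the diffusion wave

The Biot–Savart law gives
$$U(x,t)=\frac1\pi\int_{y'>0}\frac{y'\,\omega(x',y',t)}{(x-x')^2+y'^2}\,dx'dy' .$$
So $U\ge0$, $\int U\,dx=\Gamma$, and $U(x,0)=O(x^{-2})$ at infinity. Let $W(x,t)=\int_{-\infty}^xU(x',t)\,dx'$. Integrating (7) gives
$$W_t+\tfrac12U^2-U_x=-P,\qquad 0\le W\le\Gamma. \tag{9}$$

**Lemma 8.** *Let $U_*(x,t)=t^{-1/2}F(x/\sqrt t)$. Then*
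$$\int_1^\infty t^{-1/2}\|U(t)-U_*(t)\|^2\,dt<\infty .$$

*Proof.* We use the Cole–Hopf transform $\phi=e^{-W/2}\in[e^{-\Gamma/2},1]$. By (9),
$$\phi_t-\phi_{xx}=\tfrac12P\phi,\qquad U=-2\phi_x/\phi .$$
The function
$$\phi_*=e^{-\Gamma/2}+(1-e^{-\Gamma/2})\,\bar G(x/\sqrt t)$$
solves the heat equation, and $U_*=-2\partial_x\phi_*/\phi_*$.

The difference $w=\phi-\phi_*$ is bounded, and $w(x,0)=O(|x|^{-1})$ at infinity. So $w(0)\in L^2$. By Lemma 7, $w$ solves the heat equation with a source in $L^1(0,\infty;L^2)$. The energy estimate gives
$$\sup_t\|w\|^2+\int_0^\infty\|w_x\|^2\,dt<\infty.$$
Finally, $(U-U_*)\phi=-2w_x-U_*w$. Hence $\|U-U_*\|\le C(\|w_x\|+t^{-1/2}\|w\|)$, and the lemma follows. ∎

### 3.3. Squeezing vorticity against the axis

The next proposition is the core of the proof.

**Proposition 9.** *Suppose that for some $\theta<\kappa$,*
$$\|\omega(t)\|^2\le Ct^{\theta-1/2}\qquad(t\ge1). \tag{10}$$
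*Then $t^{-\beta}\|\partial_y\omega(t)\|\to\infty$ for every $\beta<(2\kappa-1)/4$.*

*Proof.* **Step 1: removing the horizontal drift.** Let $(X_0,Y_0)$ have density $\Gamma^{-1}\omega_0\mathbf 1_{y>0}$ and be independent of $B$. Define
$$X_t=X_0+\sqrt2B_t,\qquad \dot Y_t=u_2(X_t,Y_t,t),$$
$$D_T=\exp\Big(\frac1{\sqrt2}\int_0^Tu_1(X_t,Y_t,t)\,dB_t-\frac14\int_0^Tu_1(X_t,Y_t,t)^2\,dt\Big).$$
Note that $Y_t>0$ for all $t$. Since $u_1$ is bounded on $[0,T]$, Girsanov's theorem shows that $(X,Y)$ solves (8) on $[0,T]$ under the measure $D_T\,d\mathbf P$. Thus, for every Borel set $R\subset\{y>0\}$,
$$\int_R\omega(T)=\Gamma\,\mathbf E\big[D_T\,\mathbf 1_R(X_T,Y_T)\big]. \tag{11}$$
Under $\mathbf P$, the density of $X_t$ is at most $t^{-1/2}$. So
$$\mathbf E\,|f(X_t)|^2\le t^{-1/2}\|f\|^2,\qquad \mathbf E\,|f(X_t)|\le t^{-1/4}\|f\|. \tag{12}$$
We will twice use the strong law for a continuous local martingale $\mathcal M$: almost surely on $\{\langle\mathcal M\rangle_\infty=\infty\}$, we have $\mathcal M_T/\langle\mathcal M\rangle_T\to0$.

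**Step 2: the stretching rate along $X$.** The process $\xi_\sigma=\sqrt2e^{-\sigma/2}B_{e^\sigma}$ is a stationary ergodic Ornstein–Uhlenbeck process with marginal density $G$. The function $F^2$ is bounded and Lipschitz. By the ergodic theorem, almost surely,
$$\int_1^TU_*(X_t,t)^2\,dt=\int_0^{\log T}F(\xi_\sigma+e^{-\sigma/2}X_0)^2\,d\sigma=(4\kappa+o(1))\log T .$$
By (12) and Lemmas 7 and 8, the integrals
$$\int_1^\infty|U-U_*|^2(X_t,t)\,dt\qquad\text{and}\qquad\int_1^\infty|P(X_t,t)|\,dt$$
have finite expectation, so they are almost surely finite. In particular,
$$\int_1^TU(X_t,t)^2\,dt=(4\kappa+o(1))\log T\qquad\text{a.s.} \tag{13}$$

Put $S_T=\int_1^TU_x(X_t,t)\,dt$. By (9), $W_t+W_{xx}=2U_x-\frac12U^2-P$. Itô's formula gives
$$W(X_T,T)-W(X_1,1)=2S_T-\frac12\int_1^TU^2\,dt-\int_1^TP\,dt+\sqrt2\int_1^TU\,dB_t,$$
with all integrands evaluated at $(X_t,t)$. The left side is bounded. The stochastic integral is $o(\log T)$ by (13) and the strong law. Therefore
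$$S_T=(\kappa+o(1))\log T\qquad\text{a.s.} \tag{14}$$

**Step 3: errors off the axis.** Let
$$g(x,t)=\|\partial_yu_1(x,\cdot,t)\|_{L^2_y},\qquad h(x,t)=\|\partial_x\partial_yu_1(x,\cdot,t)\|_{L^2_y}.$$
Then $\|g\|\le\|\omega\|$ and $\|h\|\le\|\partial_x\omega\|$. For $y>0$, Cauchy–Schwarz and $\partial_yu_2=-\partial_xu_1$ give
$$|u_1-U|\le y^{1/2}g,\qquad |u_2+yU_x|\le y^{3/2}h. \tag{15}$$

Fix $\lambda\in(\theta,\kappa)$. By (2), $\int_T^{2T}\|h\|^2dt\le\|\omega(T)\|^2$. Together with (10) and (12), this gives, for $T\ge1$,
$$\mathbf E\int_T^{2T}t^{-\lambda/2}h(X_t,t)\,dt\le CT^{\frac14-\frac\lambda2}\|\omega(T)\|\le CT^{\frac{\theta-\lambda}2},$$
$$\mathbf E\int_T^{2T}t^{-\lambda}g(X_t,t)^2\,dt\le CT^{\frac12-\lambda}\|\omega(T)\|^2\le CT^{\theta-\lambda}.$$
Both bounds are summable over dyadic $T$. By (14), almost surely $e^{-S_t}\le t^{-\lambda}$ for all large $t$. Hence, almost surely,
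$$\mathcal K:=\int_1^\infty e^{-S_t/2}h(X_t,t)\,dt<\infty,\qquad \int_1^\infty e^{-S_t}g(X_t,t)^2\,dt<\infty. \tag{16}$$

**Step 4: trapping has positive probability.** Let $\eta_t=Y_te^{S_t}$. By (15), $|\dot\eta_t|\le\eta_t^{3/2}e^{-S_t/2}h(X_t,t)$. Integrating,
$$\eta_t^{-1/2}\ge Y_1^{-1/2}-\mathcal K/2\qquad(t\ge1).$$
On the event $\mathcal G=\{Y_1\mathcal K^2\le1\}$ we therefore have
$$Y_t\le4Y_1e^{-S_t}\qquad\text{for all }t\ge1. \tag{17}$$

We claim that $\mathbf P(\mathcal G)>0$. Choose $m>0$ with $\mathbf P(\mathcal K\le m)>0$. The variable $\mathcal K$ depends only on the path $(X_t)_{t\ge1}$. The conditional laws of this path, given different values of $(X_0,Y_0)$, are mutually absolutely continuous, because $X_1$ always has a positive density. So $\{\mathcal K\le m\}$ has positive conditional probability for every starting point.

Moreover, $Y_1\le C_1Y_0$ with a deterministic constant $C_1$, since $|u_2|\le C|y|$ for $t\le1$. Finally, $\mathbf P(C_1Y_0\le m^{-2})>0$ because the support of $\omega_0$ meets the axis. This proves the claim.

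**Step 5: conclusion.** Almost surely on $\mathcal G$, (15)–(17) give
$$\int_1^\infty|u_1(X_t,Y_t,t)-U(X_t,t)|^2\,dt<\infty .$$
So (13) also holds there with $u_1(X_t,Y_t,t)$ in place of $U(X_t,t)$. The strong law then gives $D_T=T^{-\kappa+o(1)}$ on $\mathcal G$. By (14) and (17), $Y_T\le T^{-\kappa+o(1)}$ on $\mathcal G$. Also $|X_T|\le T^{1/2+o(1)}$ almost surely.

Fix $\epsilon>0$ and let
$$R_T=\{|x|\le T^{1/2+\epsilon},\ 0<y\le T^{-\kappa+\epsilon}\}.$$
Then $T^{\kappa+\epsilon}D_T\mathbf 1_{R_T}(X_T,Y_T)\to\infty$ almost surely on $\mathcal G$. By (11) and Fatou's lemma,
$$T^{\kappa+\epsilon}\int_{R_T}\omega(T)\longrightarrow\infty .$$
On the other hand, $\omega$ vanishes on the axis, so $\omega(x,y)\le y^{1/2}\|\partial_y\omega(x,\cdot)\|_{L^2_y}$. This gives
$$\int_{R_T}\omega(T)\le CT^{\frac14-\frac{3\kappa}2+2\epsilon}\|\partial_y\omega(T)\| .$$
Hence $T^{-(2\kappa-1)/4+3\epsilon}\|\partial_y\omega(T)\|\to\infty$. Since $\epsilon$ is arbitrary, the proposition follows. ∎

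### 3.4. The exponent exceeds one half

**Lemma 10.** $\kappa_\infty>1/2$.

*Proof.* Let $H=G/\bar G$, which grows at most linearly. By monotone convergence, $\kappa_\infty=\int GH^2$. We have $H'=H^2-\xi H/2$, and integration by parts gives $\int GH'=\frac12\int\xi GH$. Therefore
$$\kappa_\infty=\int_{\mathbb R}\xi GH\,d\xi=\int_0^\infty\xi G(\xi)\,\big(H(\xi)-H(-\xi)\big)\,d\xi .$$

Put $q=\bar G(1-\bar G)$, so that $H(\xi)-H(-\xi)=-q'/q$. We use the classical identity
$$q(\xi)=\frac1\pi\int_0^1\frac{e^{-\xi^2(1+v^2)/4}}{1+v^2}\,dv .$$
Indeed, both sides equal $1/4$ at $\xi=0$ and have derivative $-2G(\xi)\int_0^\xi G$. Differentiating under the integral sign shows that $-q'/q>\xi/2$ for $\xi>0$. Hence
$$\kappa_\infty>\frac12\int_0^\infty\xi^2G\,d\xi=\frac12. \qquad ∎$$

*Proof of Theorem 1.* The energy decay is Lemma 7. By (2), hypothesis (10) always holds with $\theta=1/2$. If $\Gamma>\Gamma_*$, then $\kappa>1/2$, and Proposition 9 gives (a).

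For (b), suppose that $\|u(t)\|_{H^s}$ is bounded for some $s>\max\{2,1/\kappa\}$. Interpolation with Lemma 7 gives
$$\|\omega(t)\|^2\le Ct^{\frac1{2s}-\frac12},\qquad \|\nabla\omega(t)\|\le Ct^{(2/s-1)/4}.$$
The first bound is (10) with $\theta=1/(2s)<\kappa$. The second then contradicts Proposition 9, because $1/s<\kappa$. ∎

*Proof of Corollary 2.* Fix a dipole $\omega_0$ with $\Gamma>\Gamma_*$. For $L\ge1$, the function $\omega_0^L=L^{-1}\omega_0(x/L,y)$ is a dipole with the same circulation.

Since $\omega_0$ is odd in $y$, we have $\omega_0=\partial_y\zeta$ with $\zeta\in C_c^\infty$. The velocity of $\omega_0^L$ therefore has Fourier transform bounded by $|\widehat\zeta(Lk,l)|$. Hence $\|u_0^L\|_{H^m}\le C_mL^{-1/2}$. Take $L$ large and apply Theorem 1(a). ∎

The same computation gives $\|\Lambda^{-\sigma}u_0^L\|_{H^m}\le CL^{\sigma-1/2}$ for $0\le\sigma<1/2$. So smallness in these low-frequency norms does not restore stability when $\alpha=1$.

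## 4. Proof of Theorem 3

We place a thin vorticity perturbation in a long, weak rarefaction wave. For $\delta\le1\le L$ and a nonzero $\chi=\chi(X,Y)\in C_c^\infty((-1,1)^2)$, put
$$v_0=\delta^{s+1/2}L^{-1/2}\,\nabla^\perp\big[\chi(x/L,y/\delta)\big].$$
Then $\|v_0\|_{\dot H^r}\le\delta^{s-r}\|\chi\|_{\dot H^{r+1}}$ for $r\ge0$. Fix $\chi$ so small that $\|v_0\|_{H^s}\le\varepsilon/2$ for all such $\delta$ and $L$.

Let $\Pi_N$ be the Fourier projection onto $Y$-frequencies of modulus at least $N$. Put $c_0=\|\Pi_1\chi_{YY}\|>0$, and fix $N\ge2$ with $c_0N^{s-1}\ge4M$. We will choose $L$ large and then $\delta$ small. In this section, constants $C$ may depend on $N$ and $\chi$, but not on $L$ or $\delta$.

**Step 1: the background flow.** Choose $a\in C_c^\infty(\mathbb R)$ with $a(X)=X$ on $[-1,1]$ and $a'\ge-1/N$ everywhere. The solution of
$$\bar U_\tau+\bar U\bar U_X=0,\qquad\bar U(\cdot,0)=a,$$
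is smooth and compactly supported for $0\le\tau\le N-1$. It equals $X/(1+\tau)$ for $|X|\le1+\tau$.

Choose an odd $b\in C_c^\infty(\mathbb R)$ with $b'(0)=1$, and set
$$A=L^{1/4-\alpha},\qquad \mu=L^{3/4-\alpha},\qquad u_0=-A\,\nabla^\perp[a(x/L)b(y)].$$
This datum is mirror symmetric, and $\|u_0\|_{H^s}\le CAL^{1/2}=C\mu$. Since $\alpha>3/4$, we have $\mu\to0$ as $L\to\infty$. Let $u$ be the corresponding solution.

Use the variables $X=x/L$ and $\tau=At/L$, and let $T=(N-1)L/A$. With $\tilde U=U/A$ and $\tilde P=P/A^2$, equation (7) becomes
$$\tilde U_\tau+\tilde U\tilde U_X+\mu\Lambda^{2\alpha}\tilde U=-\tilde P_X,\qquad\tilde U(\cdot,0)=a .$$
For rescaled functions, $\Lambda$ and all norms refer to the rescaled variables. By Lemma 6 and (2),
$$\int_0^{N-1}\|\Lambda^{1-\alpha}\tilde P\|^2d\tau=\mu^{-1}\int_0^T\|\Lambda^{1-\alpha}P\|^2dt\le C\mu^{-1}\|u_0\|_{H^1}^4\le C\mu^3 .$$

The difference $V=\tilde U-\bar U$ vanishes initially and solves
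$$V_\tau+VV_X+(\bar UV)_X+\mu\Lambda^{2\alpha}V=-\tilde P_X-\mu\Lambda^{2\alpha}\bar U .$$
Consequently,
$$\frac d{d\tau}\|V\|^2+\mu\|\Lambda^\alpha V\|^2\le C\|V\|^2+C\mu^2+\mu^{-1}\|\Lambda^{1-\alpha}\tilde P\|^2 .$$
Gronwall's inequality gives $\sup_\tau\|V\|^2+\mu\int\|\Lambda^\alpha V\|^2d\tau\le C\mu^2$. Since $1-\alpha\le\alpha/2$, we have $\|V\|_{H^{1-\alpha}}^2\le\|V\|\,\|V\|_{H^\alpha}$. Hence
$$\sup_{\tau\le N-1}\|V\|\le C\mu,\qquad\int_0^{N-1}\|V\|_{H^{1-\alpha}}^2\,d\tau\le C\mu^{3/2}. \tag{18}$$

**Step 2: the thin perturbation.** Fix $L$. The symbols $O(\cdot)$ and $o(\cdot)$ now refer to $\delta\to0$, with constants that may depend on $L$.

Let $u+v$ be the solution with datum $u_0+v_0$. Since $\nabla u$ is bounded on $[0,T]$, the $L^2$ estimate for the difference gives
$$\sup_{t\le T}\|v\|^2+\int_0^T\|\Lambda^\alpha v\|^2\,dt=O(\delta^{2s}). \tag{19}$$
The vorticity $\varpi$ of $v$ solves
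$$\partial_t\varpi+(u+v)\cdot\nabla\varpi+\Lambda^{2\alpha}\varpi=-v\cdot\nabla\omega .$$

Put $Y=y/\delta$ and define
$$\varpi_a=\delta^{s-3/2}L^{-1/2}Z(X,Y,\tau),\qquad Z=\chi_{YY}\Big(\frac X{1+\tau},(1+\tau)Y\Big).$$
On the support of $Z$ we have $\bar U=X/(1+\tau)$. Therefore
$$Z_\tau+\bar UZ_X-Y\bar U_XZ_Y=0. \tag{20}$$

Let $u^{\rm lin}=(U,-yU_x)$ and
$$f=v\cdot\nabla\omega+v\cdot\nabla\varpi_a+(u-u^{\rm lin})\cdot\nabla\varpi_a .$$
The terms of $f$ have the following sizes in $L^1(0,T;L^2)$.

- By (19), $v\cdot\nabla\omega=O(\delta^s)$ and $v_1\partial_x\varpi_a=O(\delta^{2s-3/2})$.
- By (6), (19) and $\|\partial_y\varpi_a\|_{L^2_yL^\infty_x}=O(\delta^{s-2})$, we have $v_2\partial_y\varpi_a=O(\delta^{2s-2})$.
- Since $u_1-U=O(|y|)$ and $u_2+yU_x=O(y^2)$, the last term is $O(\delta^s)$.

Because $s>1$, it follows that $\|f\|_{L^1L^2}=o(\delta^{s-1})$.

Write $\varpi=\delta^{s-3/2}L^{-1/2}(Z+E)(X,Y,\tau)$. This rescaling divides $L^2$ norms by $\delta^{s-1}$, and $\|E(0)\|=O(\delta^2)$. By (20),
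$$E_\tau+\tilde u\cdot\nabla E+\mu\Lambda^{2\alpha}E=\partial_X(VYZ_Y)-V(Z_X+YZ_{XY})-\mu\Lambda^{2\alpha}Z-\tilde f .$$
Here $\tilde u$ is the rescaled velocity $u+v$, which is divergence free in $(X,Y)$, and $\|\tilde f\|_{L^1L^2}=o(1)$.

The inner product of the first term on the right with $E$ is at most $C\|V\|_{H^{1-\alpha}}\|\Lambda^\alpha E\|$. By (18), the next two terms have norm at most $C\mu$. So
$$\frac d{d\tau}\|E\|^2\le C\mu^{-1}\|V\|_{H^{1-\alpha}}^2+2\big(C\mu+\|\tilde f\|\big)\|E\| .$$
Using (18) again,
$$\sup_{\tau\le N-1}\|E\|\le C\mu^{1/4}+o(1).$$

**Step 3: conclusion.** Take $L$ so large that $T\ge M$, $\|u_0\|_{H^s}\le\varepsilon/2$ and $C\mu^{1/4}\le c_0/4$. Then take $\delta$ so small that $\sup\|E\|\le c_0/2$.

At $\tau=N-1$ we have $Z=\chi_{YY}(X/N,NY)$, so $\|\Pi_NZ\|=c_0$. Therefore
$$\|v(T)\|_{\dot H^s}=\|\varpi(T)\|_{\dot H^{s-1}}\ge(N/\delta)^{s-1}\delta^{s-1}\|\Pi_N(Z+E)\|\ge\tfrac12c_0N^{s-1}\ge2M .$$
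Both $u$ and $u+v$ have data in $C_c^\infty$ of $H^s$ norm at most $\varepsilon$. At least one of them has $H^s$ norm at least $M$ at time $T$. ∎

## 5. Proof of Theorem 4

**The flow on $H^1$.** By (2) and compactness, every $u_0\in H^1_{\rm div}$ has a global weak solution with $u\in L^\infty_tH^1$ and $\Lambda^\alpha u\in L^2_tH^1$, both bounded by $C\|u_0\|_{H^1}$. Higher norms of this solution are understood to take values in $[0,\infty]$.

The solution is unique in this class. For $\alpha=1$ this is known [LZZ]; we give the short argument for our range. If $v$ is the difference of $u$ and another solution, (4)–(6) and interpolation give
$$\Big|\int v_1\partial_xu\cdot v\Big|\le C\|\Lambda^\alpha u\|_{H^1}\|v\|_{L^2_yL^\infty_x}\|\Lambda^{1-\alpha}v\|\le C\|\Lambda^\alpha u\|_{H^1}\|v\|^{3-\frac3{2\alpha}}\|\Lambda^\alpha v\|^{\frac3{2\alpha}-1},$$
$$\Big|\int v_2\partial_yu\cdot v\Big|\le\|\partial_yu\|\,\|v_2\|_{L^\infty_yL^2_x}\|v\|_{L^2_yL^\infty_x}\le C\|u\|_{H^1}\|v\|^{2-\frac1\alpha}\|\Lambda^\alpha v\|^{\frac1\alpha}.$$
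Since $\frac3{2\alpha}-1\le1$ and $\frac1\alpha<2$, Young's inequality yields
$$\frac d{dt}\|v\|^2\le C\big(1+\|\Lambda^\alpha u\|_{H^1}^2\big)\|v\|^2,$$
with $C$ depending on $\|u\|_{L^\infty H^1}$. Hence $v=0$.

Now suppose $u_0^j\rightharpoonup u_0$ weakly in $H^1$. The solutions $u^j$ are bounded in the class above, and $\partial_tu^j$ is bounded in $L^\infty H^{-1}$. By the Aubin–Lions lemma and uniqueness, $u^j\to u$ in $C([0,T];L^2_{\rm loc})$ for every $T$. Thus
$$\|u(t)\|_{H^r}\le\liminf_{j\to\infty}\|u^j(t)\|_{H^r}\qquad\text{for all }t\ge0,\ r\ge1. \tag{21}$$

**The Baire argument.** For $n\ge1$ let
$$\mathcal O_n=\{u_0\in H^s_{\rm div}:\ \|u(t)\|_{H^r}>n\,t^\beta\text{ for some }t\ge n\}.$$
For the first assertion take $r=s$ and $\beta=0$. For the second take $r=2$ and $\beta<(2\kappa_\infty-1)/4$.

The set $\mathcal O_n$ is translation invariant, and it is open by (21). It contains elements $w_0$ of arbitrarily small $H^s$ norm. In the first case this is Theorem 3. In the second it follows from the proof of Corollary 2, with $\Gamma$ large.

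Let $f\in H^s_{\rm div}$ be arbitrary. As $j\to\infty$, the data $f(\cdot+je_1)+w_0$ converge weakly to $w_0$. By (21) they belong to $\mathcal O_n$ for large $j$, and so do their translates $f+w_0(\cdot-je_1)$. Hence $\mathcal O_n$ is dense.

Intersect these sets over $n$ and, for the second assertion, over rational $\beta$. Baire's theorem completes the proof. ∎

## 6. Proof of Theorem 5

Replacing $z$ by $\gamma^{-1}z(\cdot,t/\gamma)$ and $\nu$ by $\nu/\gamma$, we may assume $\gamma=1$. By [WYZZ, Remark 2.1], system (3) is locally well posed in $H^2$, solutions continue while their $H^2$ norm is bounded, and it suffices to prove a priori bounds for smooth solutions.

### 6.1. Stability

Define
$$e^\pm(y,t)=\sum_{|j|\le2}\int|\partial^jz^\pm|^2dx,\qquad d^\pm(y,t)=\sum_{|j|\le2}\int|\partial_x\partial^jz^\pm|^2dx,$$
$$\mathcal E=\int(e^++e^-)\,dy,\qquad J=\int e^+e^-\,dy,\qquad Q=\iint_{y>y'}e^+(y)\,e^-(y')\,dy\,dy' .$$
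Apply $\partial^j$ to the equation for $z^+$, multiply by $\partial^jz^+$, and integrate in $x$ only. The commutator terms are of two types, with $1\le|j'|\le2$ and $|j''|\le1$:
$$\int\partial^{j'}z_1^-\;\partial_x\partial^{j''}z^+\cdot\partial^jz^+\,dx,\qquad\int\partial^{j'}z_2^-\;\partial_y\partial^{j''}z^+\cdot\partial^jz^+\,dx .$$

In the first type, $\|\partial_x\partial^{j''}z^+\|_{L^\infty_x}\le C\sqrt{d^+}$. In the second, incompressibility gives $\partial^{j'}z_2^-=\pm\partial_xw$, where $w$ is a derivative of order at most one of a component of $z^-$. Then $\|w\|_{L^\infty_x}\le C\sqrt{e^-}$, and we integrate by parts in $x$. Both types are therefore bounded by $C\sqrt{e^-e^+d^+}$.

The same argument applies to $z^-$. By Young's inequality,
$$(\partial_t\mp\partial_y)e^\pm+\partial_yf^\pm+\nu d^\pm\le C\nu^{-1}e^+e^-, \tag{22}$$
where
$$f^\pm=\sum_{|j|\le2}\int\big(z_2^\mp|\partial^jz^\pm|^2+2\,\partial^jp\,\partial^jz_2^\pm\big)\,dx .$$

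The pressure satisfies $\|p\|\le C\|z^+\otimes z^-\|$ and $-\Delta p=\partial_kz_l^+\partial_lz_k^-$. In each product appearing in $z^+\otimes z^-$, $\Delta p$ or $\nabla\Delta p$, one factor has at most one derivative and can be estimated in $L^\infty_x$. Hence $\|p\|_{H^3}\le C\sqrt J$. By (4),
$$|f^\pm|\le C\sqrt{\mathcal E}\,e^\pm+C\sqrt{Je^\pm},\qquad\text{and so}\qquad\int|f^\pm|\,e^\mp\,dy\le C\sqrt{\mathcal E}\,J .$$

Integrate (22) in $y$, first with weight $1$. Then integrate it with the weight $\int_{-\infty}^ye^-$ for the upper sign and $\int_y^\infty e^+$ for the lower sign. We obtain
$$\mathcal E'\le C_1\nu^{-1}J,\qquad Q'\le-\big(2-C\sqrt{\mathcal E}-C\nu^{-1}\mathcal E\big)J .$$
As long as $\mathcal E\le c_1\min\{1,\nu\}$, with $c_1$ a small absolute constant, we have $Q'\le-J$. Then $\mathcal E+C_1\nu^{-1}Q$ is nonincreasing. Since $0\le Q\le\mathcal E^2$, this gives $\mathcal E(t)\le2\mathcal E(0)$. A continuity argument proves (a).

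### 6.2. Optimality

We let a long, weak $z^-$ wave shear a packet of $z^+$. In the frame moving with $z^+$, the linear transport terms in (3) become $0$ for $z^+$ and $2\partial_yz^-$ for $z^-$.

**The data.** Fix a nonzero $\chi\in C_c^\infty((-1,1)^2)$, and fix $\Psi\in C_c^\infty(\mathbb R^2)$ equal to $x^2/2$ on $[-1,1]\times[-3,3]$. For parameters $N\ge2$ and $\varepsilon,\delta\in(0,1)$, put
$$\ell=N^2/\varepsilon^2,\qquad\sigma=\varepsilon^2/N,\qquad\varphi=y-\sigma tx,$$
$$\bar z=\sigma\nabla^\perp\Big[\Psi\Big(x,\frac{y-2t}\ell\Big)\Big],\qquad z_a=\frac{\varepsilon\delta^3}{|\nabla\varphi|}\,\nabla^\perp\big[\chi(x,\varphi)\sin(\varphi/\delta)\big].$$
Both fields are divergence free, since $|\nabla\varphi|$ depends only on $t$.

Take $z_0^+=z_a(0)$ and $z_0^-=\bar z(0)$. Then $\|z_0\|_{H^2}\le C_0\varepsilon$ with an absolute constant $C_0\ge1$. Set $\varepsilon=K\sqrt\nu/C_0$. The hypothesis $\nu\le K^{-4}$ gives $\varepsilon\le1/K$.

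We will choose $N$ large, then $\delta$ small, then $K$ large. In particular, we may assume $\nu\ell=C_0^2N^2/K^2\le\delta^3$. Suppose for contradiction that $\sup_t\|z(t)\|_{H^2}\le M\|z_0\|_{H^2}$. Then the solution is global, and $\|z^+\|_\infty\le C\varepsilon\le1$. Here and below $C$ depends only on $M$ and $N$, and $0\le t\le\ell$.

**The $z^-$ wave is barely disturbed.** The $L^2$ estimate gives $\|z^+\|\le C\varepsilon\delta^2$. The difference $r=z^--\bar z$ solves
$$\partial_tr+2\partial_yr+z^+\cdot\nabla r+\nabla p-\nu\partial_x^2r=-z^+\cdot\nabla\bar z+\nu\partial_x^2\bar z .$$
The right side has $L^1L^2$ norm at most $C(\ell\sigma\varepsilon\delta^2+\nu\ell\varepsilon)\le C\varepsilon\delta^2$. Hence
$$\sup_t\|r\|^2+\nu\int_0^\ell\|\partial_xr\|^2dt\le C\varepsilon^2\delta^4 .$$
It follows that $\|p\|\le C\|z^+\otimes(\bar z+r)\|\le C\varepsilon^2\delta^2$, and so $\int_0^\ell\|p\|^2dt\le C\varepsilon^2\delta^4$.

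Choose a smooth weight $\rho(y)$ with $|\rho|\le C$, $0\le\rho'\le1$, and $\rho'=1$ for $|y|\le N+1$. Testing the equation for $r$ against $\rho r$ gives
$$\int_0^\ell\!\!\int\rho'\Big(1+\frac{z_2^+}2\Big)|r|^2\le C\varepsilon^2\delta^4+\int_0^\ell\!\!\int\rho'|p|\,|r| .$$
By Young's inequality,
$$\int_0^\ell\!\!\int_{|y|\le N+1}|r|^2\le C\varepsilon^2\delta^4. \tag{23}$$

**The packet is sheared.** The support of $z_a$ lies in $\{|x|\le1,\ |y|\le N+1\}$, where $\bar z=(0,\sigma x)$. There, the operator $\partial_t+\bar z\cdot\nabla$ annihilates $x$ and $\varphi$. With $n(t)=\nabla\varphi/|\nabla\varphi|$,
$$z_a=\varepsilon\delta^2\chi(x,\varphi)\cos(\varphi/\delta)\,n^\perp+\frac{\varepsilon\delta^3}{|\nabla\varphi|}\sin(\varphi/\delta)\,\nabla^\perp[\chi(x,\varphi)] .$$
Since $n$ is a unit vector, $\frac d{dt}n^\perp=m(t)\nabla\varphi$ with $|m|\le\sigma$. Consequently,
$$(\partial_t+\bar z\cdot\nabla)z_a=\nabla\big[\varepsilon\delta^3m\,\chi(x,\varphi)\sin(\varphi/\delta)\big]+\mathcal R,\qquad\|\mathcal R\|\le C\sigma\varepsilon\delta^3 .$$

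The error $w=z^+-z_a$ vanishes initially and, for some scalar $q$, solves
$$\partial_tw+z^-\cdot\nabla w+\nabla q-\nu\partial_x^2w=-\mathcal R+\nu\partial_x^2z_a-r\cdot\nabla z_a .$$
We have $\|z_a\|_{H^2}\le C\varepsilon$ and $\|\nabla z_a\|_\infty\le C\varepsilon\delta$. With (23), the $L^2$ estimate gives
$$\|w(\ell)\|\le C\big(\ell\sigma\varepsilon\delta^3+\nu\ell\varepsilon+\sqrt\ell\,\varepsilon^2\delta^3\big)\le C\varepsilon\delta^3 .$$

At $t=\ell$ we have $\nabla\varphi=(-N,1)$. For small $\delta$, the part of $z_a(\ell)$ with frequencies of modulus at least $N/(2\delta)$ therefore has $L^2$ norm at least $\frac12\varepsilon\delta^2\|\chi\|$. Decreasing $\delta$ if necessary, we conclude that
$$\|z^+(\ell)\|_{H^2}\ge c_2N^2\varepsilon$$
with an absolute constant $c_2>0$. This is a contradiction once $c_2N^2>MC_0$, which proves (b). ∎
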